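\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{rmk}[lemma]{Remark}

\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\ug}{\mathcal{U}(\mathfrak{g})}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title{The isomorphism problem for simple modules over finite dimensional Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The simple modules over any finite dimensional complex Lie algebra are shown to be classified, in a Borel way, by one real number modulo $\bb{Q}$. For a semisimple Lie algebra this is best possible unless the algebra is $\fr{sl}_2$, where one real number is enough. This determines the exact Borel complexity of the classification problem for every semisimple Lie algebra. The reason is algebraic: once superfluous parameters are removed, the isomorphisms in a family of simple modules are governed by virtually abelian groups of birational transformations.
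\end{abstract}

\section{Introduction}

How hard is it to classify the simple modules over a complex Lie algebra $\fr{g}$? Among simple Lie algebras, a general answer is available only for $\fr{sl}_2$, where Block \cite{Bl} reduced the problem to similarity of irreducible elements in a principal ideal domain. In higher rank the problem is regarded as wide open, see \cite{GKM}.

Progress has come from special classes. Mathieu \cite{Mat} completed the classification of simple weight modules with finite dimensional weight spaces, and arbitrary simple weight modules over $\fr{sl}_3$ are treated in \cite{GHN}. Other classes are the \emph{Whittaker modules} \cite{Kos}, the \emph{Gelfand--Zetlin modules} \cite{DFO} and the \emph{$\ca{U}(\fr{h})$-free modules} \cite{Ni}. Parabolic induction produces more simple modules, see \cite{MaSt}. In particular Cai, Liu, Nilsson and Zhao \cite{CLNZ} determined which generalized Verma modules over $\fr{sl}_{n+2}$ induced from Nilsson's modules are simple. Beyond such classes lie the non-holonomic simple modules, discovered by Stafford \cite{St} and shown to be abundant by Bernstein and Lunts \cite{BL}.

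The present paper takes up the general problem which motivates \cite{CLNZ}, with no restriction on the simple modules. We use the standard meaning of classification introduced by Mackey \cite{Mac}: one asks for complete invariants which are Borel functions of the data defining a module. Here the data are the finitely many complex coefficients of a presentation by generators and relations. Some such requirement is necessary, since arbitrary complete invariants exist for reasons of cardinality.

A Borel classification problem is \emph{smooth} if it has a complete Borel invariant in $\bb{R}$. The simplest non-smooth problem is that of real numbers modulo $\bb{Q}$, see \cite{HKL}. Many problems are strictly harder than this, for example the classification of torsion-free abelian groups of rank two \cite{Hj}. For irreducible representations of a separable $C^*$-algebra, the problem is smooth in type I \cite{Gl}, and otherwise it is strictly harder than $\bb{R}/\bb{Q}$, see \cite{KLP}. Our main result shows that enveloping algebras behave differently (Theorem \ref{mainthm} is the full statement).

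\begin{thm}\label{introthm}
Let $\fr{g}$ be a finite dimensional complex Lie algebra.
\begin{itemize}
\item[(i).] There is a real valued Borel function $\iota$ on the presentations of $\fr{g}$-modules of finite length such that $c$ and $c'$ present isomorphic modules if and only if $\iota(c)-\iota(c')\in\bb{Q}$.
\item[(ii).] If $\fr{g}$ is semisimple, the classification of holonomic simple $\fr{g}$-modules is smooth. In particular so is the classification of all simple $\fr{sl}_2$-modules.
\item[(iii).] If $\fr{g}$ is semisimple of rank at least $2$, the classification of simple $\fr{g}$-modules is not smooth, and it is Borel bireducible with that of real numbers modulo $\bb{Q}$.
\end{itemize}
\end{thm}

So the problem becomes strictly harder from rank one to rank two, and never again. In this sense, classifying all modules of finite length over $E_8$ is no harder than classifying simple modules over $\fr{sl}_3$.

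The key step is a counting argument. In a family with the least possible number of parameters, the number of members isomorphic to a given one by maps of degree at most $r$ is bounded by a polynomial in $r$ (Lemma \ref{growth}). This also has a purely algebraic consequence. Parameters of simple modules are often determined only up to integer shifts and finitely many symmetries, as for weights modulo the root lattice or for Gelfand--Zetlin tableaux. We prove a version of this for all simple modules. Up to a finite correspondence, the identifications generated by isomorphisms of bounded degree are the orbits of a group of birational transformations which contains a lattice of finite index (Lemma \ref{lattice}).

Section \ref{section2} contains the setup and the algebraic lemmas, including an explicit family of simple modules parametrized by $\bbc/(\bb{Z}+\sqrt2\,\bb{Z})$. The main theorem is deduced from them in Section \ref{section3}.

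\begin{rmk}
Theorem \ref{introthm} concerns the existence of invariants. It gives neither a closed formula for $\iota$ nor an explicit list of the simple modules. Part (i) uses only polynomial growth, and it holds for every finitely generated left Noetherian complex algebra of finite Gelfand--Kirillov dimension.
\end{rmk}

\section{Technical lemmas}\label{section2}

Let $A$ be a finitely generated complex algebra, and let $A_r$ be the span of the products of at most $r$ generators. We assume that $\dim A_r=O(r^\gamma)$ for some $\gamma$. The main example is $A=\ug$ with its usual filtration and $\gamma=\dim\fr{g}$.

Fix a basis of $A$ containing $1$ and a basis of each $A_r$. Fix also a countable algebraically closed field $\Bbbk\subset\bbc$ containing its structure constants. The group $\Sigma=\Aut(\bbc/\Bbbk)$ acts on $A$ through the coefficients, by filtered ring automorphisms. Hence it acts on isomorphism classes of $A$-modules, preserving simplicity, length and $\dim\End$. The word \emph{invariant}, applied to a set, refers to $\Sigma$.

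A \emph{presentation} is a point of
\[
\ca{P}=\bigsqcup_{m,n,s}\Mat_{m\times n}(A_s),
\]
a countable disjoint union of complex affine spaces with its usual Borel structure. A matrix $c\in\ca{P}$ presents the module $M_c=A^n/A^mc$. Every $\fr{g}$-module $M$ of finite length has a presentation. It also satisfies $\dim\End M<\infty$, because simple modules of countable dimension have only scalar endomorphisms.

For a point $c$ of an affine space, the \emph{locus} $Y$ of $c$ is the smallest closed subvariety defined over $\Bbbk$ which contains $c$. It is irreducible, and its dimension is the transcendence degree of $\Bbbk(c)$ over $\Bbbk$. The orbit $\Sigma c$ is the set $Y^\circ$ of \emph{generic points} of $Y$, obtained by removing the countably many proper closed subvarieties defined over $\Bbbk$. Thus there are countably many orbits and each is Borel. Consequently
\begin{equation}\label{borel}
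\text{every invariant subset of a countable disjoint union of affine spaces is Borel.}
\end{equation}
This applies to the set of presentations of simple modules, to the isomorphism relation in $\ca{P}\times\ca{P}$, and to the similar sets below.

We will once need to describe modules by other data than presentations. A \emph{system of descriptions} is an invariant subset $\ca{D}$ of a countable disjoint union of affine spaces, with a $\Sigma$-equivariant map $c\mapsto M_c$ to isomorphism classes of finitely presented modules. A description $c$ is \emph{minimal} if its locus has the least dimension among the loci of all descriptions of $M_c$ in $\ca{D}$. All points of $\Sigma c$ are then minimal.

\begin{lemma}\label{minimal}
Let $c$ be a minimal description with locus $Y$, and let $\Xi$ be the set of descriptions of $M_c$ lying in $Y$. Then $\Xi\subseteq Y^\circ$, and every constructible set contained in $\Xi$ is finite. If $\ca{D}=\ca{P}$, then $\Xi$ is countable.
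\end{lemma}

\begin{proof}
A point of $Y\setminus Y^\circ$ has a locus of smaller dimension, so it is not in $\Xi$. Suppose $T\subseteq\Xi$ is constructible and infinite. Some coordinate takes infinitely many values on $T$, hence all but finitely many complex values. So it takes a value in $\Bbbk$ at some $z\in T$. Since this coordinate is not constant on $Y$, we get $z\notin Y^\circ$, a contradiction.

For presentations, $M_z\cong M_c$ if and only if for some $r$ there are matrices over $A_r$ with
\[
cX=X'z,\qquad z\tilde X=\tilde X'c,\qquad X\tilde X-1=Rc,\qquad \tilde XX-1=\tilde Rz .
\]
For fixed $r$ this is a constructible condition on $z$, by Chevalley's theorem. Hence $\Xi$ is a countable union of finite sets.
\end{proof}

For $y,z\in\Mat_{m\times n}(A_s)$ put
\[
H_r(y,z)=\{(X,X')\in\Mat_{n\times n}(A_r)\times\Mat_{m\times m}(A_r)\mid yX=X'z\}.
\]
Such a pair induces the homomorphism $M_y\to M_z$, $v\mapsto vX$, and every homomorphism arises in this way for some $r$.

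Set $\rho(y,y)=0$. For $y\ne z$, let $\rho(y,z)$ be the least $r\geq1$ such that both $H_r(y,z)$ and $H_r(z,y)$ contain a pair inducing an isomorphism, and let $\rho(y,z)=\infty$ if there is none. Multiplying pairs gives the triangle inequality. So $\rho$ is a $\Sigma$-invariant metric, finite exactly on pairs presenting isomorphic modules.

\begin{lemma}\label{growth}
Let $c$ be a minimal presentation with $\dim\End M_c<\infty$, let $Y$ be its locus, and put $D=\gamma(\dim Y+1)$. Then
\[
\beta(r)=|\{z\in Y\mid\rho(y,z)\le r\}|
\]
is finite and independent of $y\in Y^\circ$, and $\beta(r)=O(r^D)$.
\end{lemma}

\begin{proof}
Since $\Sigma$ is transitive on $Y^\circ$, we may take $y=c$. Fix $r\geq 1$. The space $H_r(c,z)\oplus H_r(z,c)$ is the kernel of a matrix $T(z)$ with
\[
q=2(m^2+n^2)\dim A_r
\]
columns, whose entries are polynomials of degree at most $1$ in $z$. For $0\le j\le q$ let
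\[
Y_j=\{z\in Y\mid \operatorname{rank}T(z)\le j\}.
\]
Suppose $z_0\in Y$ satisfies $\rho(c,z_0)\le r$, and let $j=\operatorname{rank}T(z_0)$. We claim that $z_0$ is an isolated point of $Y_j$.

If not, there is an irreducible locally closed curve $C\subseteq Y_j$ through $z_0$. After removing finitely many points other than $z_0$, the rank of $T$ is constant on $C$, so the kernels form a vector bundle. Choose an element of $\ker T(z_0)$ inducing isomorphisms in both directions. After shrinking $C$ again it extends to a regular section. This gives homomorphisms
\[
\varphi_z:M_c\to M_z,\qquad \psi_z:M_z\to M_c\qquad(z\in C).
\]
The map $z\mapsto\psi_z\varphi_z$ is a regular map to the finite dimensional algebra $\End M_c$, and its value at $z_0$ is invertible. Hence, for all but finitely many $z\in C$, we have $M_z\cong M_c\oplus N_z$ for some module $N_z$.

By Lemma \ref{minimal}, $z_0\in Y^\circ$. So $C$ meets each proper closed subvariety of $Y$ defined over $\Bbbk$ in a finite set, and all but countably many points of $C$ lie in $Y^\circ$. For these points $\dim\End M_z=\dim\End M_c$, which forces $N_z=0$. Thus uncountably many points of $Y$ present $M_c$. This contradicts Lemma \ref{minimal} and proves the claim.

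The set $Y_j$ is cut out in $Y$ by minors, which are polynomials of degree at most $q+1$. By B\'ezout's inequality \cite[Proposition 2.3]{HS}, such a set has at most $\deg(Y)(q+1)^{\dim Y}$ irreducible components, whatever the number of equations. Summing over $j$ we obtain
\[
\beta(r)\le\deg(Y)(q+1)^{\dim Y+1}=O(r^D).\qedhere
\]
\end{proof}

In the next lemma we use Bj\"ork's theorem on pure modules \cite{Bj}. For $\ug$ it says the following. If $M$ is finitely generated and all its nonzero submodules have Gelfand--Kirillov dimension $\delta$, then $M$ has a good filtration for which all nonzero $S(\fr{g})$-submodules of $\operatorname{gr}M$ have dimension $\delta$. We call such a filtration \emph{pure}. The idea of summing the translates of a filtration is modelled on the saturation of lattices by G\'erard and Levelt \cite{GL}.

\begin{lemma}\label{distortion}
Let $A=\ug$, let $c$ be a minimal presentation of a simple module $M$, and let $\sigma\in\Sigma$ satisfy $M_{\sigma c}\cong M$. If $\rho(c,\sigma^ic)=o(i)$ as $i\to\infty$, then $\{\sigma^ic\mid i\in\bb{Z}\}$ is finite.
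\end{lemma}

\begin{proof}
Put $\rho_i=\rho(c,\sigma^ic)=\rho_{-i}$, and let $F_j$ be the image of $(A_j)^n$ in $M$. The automorphism $\sigma$ induces a semilinear bijection $M_c\to M_{\sigma c}$ which respects these filtrations. Composing it with an isomorphism $M_{\sigma c}\to M_c$, we get an additive bijection $\tau:M\to M$ with $\tau(av)=\sigma(a)\tau(v)$. By Schur's lemma, $\tau^i$ agrees up to a scalar with any map obtained in this way from $\sigma^i$. Hence
\begin{equation}\label{shift}
\tau^iF_j\subseteq F_{j+\rho_i}.
\end{equation}

We claim that there is $t$ with $\tau^iF_0\subseteq F_t$ for all $i\ge0$. This is clear if $\dim M<\infty$. Otherwise $\dim F_j=ej^\delta/\delta!+O(j^{\delta-1})$ with $e,\delta\ge1$. For good filtrations $F'\subseteq F''$ of $M$, define the nonnegative integer $[F'':F']$ by
\[
\dim F''_j/F'_j=[F'':F']\,\frac{j^{\delta-1}}{(\delta-1)!}+o(j^{\delta-1}).
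\]
This index is additive in chains.

Consider the good filtrations $F^{(i)}=F+\tau F+\dots+\tau^iF$, and put $\epsilon_i=[F^{(i+1)}:F^{(i)}]$. From $F^{(i+1)}=F+\tau F^{(i)}$ we see that $\epsilon_{i+1}\le\epsilon_i$. By \eqref{shift},
\[
\epsilon_0+\dots+\epsilon_{i-1}=[F^{(i)}:F]\le e\max_{0\le l\le i}\rho_l=o(i).
\]
So $\epsilon_i=0$ for all $i\geq i_0$, for some $i_0$. Choose a pure filtration $F'$, shifted so that it contains $F^{(i_0)}$. For each $i$, the filtration $F''=F'+F^{(i)}$ satisfies $[F'':F']=0$.

Suppose $F''\ne F'$. Then there are $l$ and $v\in F'_l\setminus F'_{l-1}$ with $v\in F''_{l-1}$. The subspace $A_jv$ lies in $F''_{j+l-1}$. Its image modulo $F'_{j+l-1}$ is $S^j(\fr{g})\bar v$, where $\bar v\neq0$ is the symbol of $v$. By purity, the dimension of this image is at least a positive multiple of $j^{\delta-1}$ for large $j$. This contradicts $[F'':F']=0$. Hence $F^{(i)}\subseteq F'$ for all $i$, and the claim follows.

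The same argument applies to $\sigma^{-1}$. After enlarging $t$, for every $i\in\bb{Z}$ an isomorphism $M_{\sigma^ic}\to M_c$ is therefore given by a matrix $X$ over $A_t$. The rows of $(\sigma^ic)X$ lie in the fixed finite dimensional space $A^mc\cap(A_{s+t})^n$. So $X$ extends to a pair in $H_r(\sigma^ic,c)$, with $r$ independent of $i$. Applying $\sigma^{i}$ to the pair for $-i$, we get such a pair in $H_r(c,\sigma^ic)$. Thus $\rho_i$ is bounded, and Lemma \ref{growth} finishes the proof.
\end{proof}

For holonomic modules we need a version with parameters of the classical bound by indicial equations. The \emph{degree} of a rational function is the larger of the degrees of its numerator and denominator in lowest terms.

\begin{lemma}\label{ode}
Let $Z$ be an irreducible complex affine variety, and let $B_1,\dots,B_p$ be square matrices of the same size over $\bbc(Z)(x_1,\dots,x_p)$. There is a dense Zariski open set $Z_0\subseteq Z$ on which the $B_i(z)$ are defined and the degrees of the entries of the rational solutions $u$ of
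\[
\partial_iu=B_i(z)u\qquad(1\le i\le p)
\]
are bounded locally uniformly in $z$, for the classical topology.
\end{lemma}

\begin{proof}
It suffices to bound the degree in one variable $x_i$ of one entry $u_l$. Each $\partial_i^ju_l$ is a linear form in $u$ with coefficients in $\bbc(Z)(x_1,\dots,x_p)$. A linear dependence among these forms gives a nonzero operator $\sum_ja_j\partial_i^j$, with $a_j\in\bbc[Z][x_1,\dots,x_p]$, which kills $u_l$.

Regard it as an ordinary differential operator in $x_i$, with parameters $(z,x')\in Z\times\bbc^{p-1}$. There is a dense Zariski open set $T$ of parameters on which the distinct zeros of the leading coefficient are locally holomorphic functions, and the orders of all $a_j$ at these zeros and at $\infty$ are locally constant. The indicial polynomials at these points then have locally constant degree and holomorphic coefficients, so their roots are locally bounded. A rational solution has poles only at these points, and the order of each pole is the absolute value of such a root. Hence its degree is locally bounded on $T$.

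Take for $Z_0$ the projection of $T$, shrunk so that the $B_i(z)$ are defined. Each point of $Z_0$ has a neighbourhood $U$ such that one bound holds on $U\times U'$, for some ball $U'\subseteq\bbc^{p-1}$. Substituting a general $x'\in U'$ does not change the degree of $u_l$ in $x_i$. This gives the required bound on $U$.
\end{proof}

We now construct the family which rules out smoothness. Let $\ell\ge2$, and let $\ca{W}_\ell$ be the Weyl algebra with generators $x_i,\partial_i$ $(1\le i\le\ell)$. Put
\[
f=x_1x_2(x_1-1),\qquad \xi=x_1\partial_1+\sqrt2\,x_2\partial_2,\qquad \ca{W}=\ca{W}_\ell[f^{-1}].
\]
Let $\ca{S}\subset\ca{W}$ be the subalgebra generated by all $x_i$ and all $f^2\partial_i$. For $a\in\bbc$, let $L_a$ be the $\ca{W}$-module generated by a vector $v$ with relations
\[
(\xi-f^{-3}-a)v=0,\qquad \partial_iv=0\quad(3\le i\le\ell).
\]
The leading coefficient argument in the following proof is of the kind used by Stafford \cite{St}.

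\begin{lemma}\label{family}
Let $R$ be any algebra with $\ca{S}\subseteq R\subseteq\ca{W}$. Each $L_a$ is a simple $R$-module, and $L_a\cong L_{a'}$ over $R$ if and only if $a-a'\in\bb{Z}+\sqrt2\,\bb{Z}$.
\end{lemma}

\begin{proof}
First take $R=\ca{W}$. The module $L_a$ is the tensor product of the corresponding module for $\ell=2$ with the simple $\ca{W}_{\ell-2}$-module $\bbc[x_3,\dots,x_\ell]$. So we may assume $\ell=2$.

Put $B=\bbc[x_1,x_2,f^{-1}]$, $g=f^{-3}$ and $\theta=x_2\partial_2$. Monomials are eigenvectors of $\xi$ with distinct eigenvalues. Hence a nonzero $\xi$-stable ideal of $B$ contains a monomial, and equals $B$.

The map $u\mapsto uv$ identifies $B[\theta]=\bigoplus_jB\theta^j$ with $L_a$. Under it, $\xi-g-a$ acts by the derivation $\Delta(u)=[\xi-g,u]$, for which
\[
\Delta(b)=\xi(b)\quad(b\in B),\qquad \Delta(\theta)=-3g.
\]
Let $N$ be a nonzero submodule, and let $j$ be the least degree in $\theta$ of its nonzero elements. The coefficients of $\theta^j$ in its elements of degree at most $j$ form a nonzero $\xi$-stable ideal. So $N$ contains an element $u=\theta^j+b\theta^{j-1}+\cdots$.

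Suppose $j>0$. Minimality gives $\Delta(u)=0$, so $\xi(b)=3jg$. The coefficient $b_0(x_1)$ of $x_2^{-3}$ in $b$ then satisfies, near $x_1=1$,
\[
\frac{d}{dx_1}\big(x_1^{-3\sqrt2}\,b_0\big)=3j\,x_1^{-3\sqrt2-4}(x_1-1)^{-3}.
\]
The left side has residue $0$ at $1$, while the right side has residue $\frac{3j}{2}(3\sqrt2+4)(3\sqrt2+5)$. Hence $j=0$ and $N=L_a$.

It follows that $L_{a'}\cong L_a$ if and only if $\Delta(u)=(a'-a)u$ for some $u\neq0$. The leading coefficient of such a $u$ is an eigenvector of $\xi$ with eigenvalue $a'-a$. It generates a $\xi$-stable ideal, so it is a unit of $B$, that is, a multiple of some $x_1^ix_2^j(x_1-1)^l$. Such a function is an eigenvector only if $l=0$, and then $a'-a=i+j\sqrt2$. Conversely, in this case we may take $u=x_1^ix_2^j$.

It remains to pass from $\ca{W}$ to $\ca{S}$, for any $\ell\geq2$. Conjugation by $f^{\pm1}$ preserves $\ca{S}$, so $f\ca{S}=\ca{S}f$ and $\ca{W}=\bigcup_jf^{-j}\ca{S}$. Since $v=f^3(\xi-a)v\in f\ca{S}v$, we have $\ca{S}v=f\ca{S}v$. Thus $\ca{S}v$ is stable under $f^{-1}$ and equals $L_a$. By simplicity over $\ca{W}$, any nonzero $\ca{S}$-submodule contains $f^jv$ for some $j$. It therefore contains $\ca{S}f^jv=f^jL_a=L_a$. Finally, an $\ca{S}$-linear map between $\ca{W}$-modules is $\ca{W}$-linear.
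\end{proof}

\section{Proof of the main theorem}\label{section3}

A \emph{Borel reduction} of an equivalence relation $E$ to an equivalence relation $E'$ is a Borel map $\phi$ such that $y\,E\,z$ if and only if $\phi(y)\,E'\,\phi(z)$. Two relations are \emph{bireducible} if each has a Borel reduction to the other. A Borel equivalence relation is \emph{hyperfinite} if it is the union of an increasing sequence of Borel equivalence relations with finite classes. Write $E_v$ for congruence modulo $\bb{Q}$ on $\bb{R}$. We use the following facts about standard Borel spaces.
\begin{itemize}
\item[(a)] A Borel subset of a product with countable vertical sections is a countable union of graphs of Borel functions with Borel domains (Lusin--Novikov, \cite[Theorem 18.10]{Ke}).
\item[(b)] A locally finite Borel graph has a Borel maximal independent set \cite{KST}.
\item[(c)] Let $F\subseteq E$ be Borel equivalence relations such that $F$ is hyperfinite and each $E$-class contains finitely many $F$-classes. Then $E$ is hyperfinite \cite[Proposition 1.3]{JKL}.
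\item[(d)] Every hyperfinite relation has a Borel reduction to $E_v$, and $E_v$ has a Borel reduction to every non-smooth Borel equivalence relation \cite{DJK,HKL}.
\end{itemize}

The next proof adapts the argument by which Jackson, Kechris and Louveau \cite{JKL}, following Weiss, treated actions of groups of polynomial growth. Here the transitivity of $\Sigma$ on $Y^\circ$ provides the uniformity which they obtain from the group. We order each affine space lexicographically by real and imaginary parts.

\begin{lemma}\label{hyperfinite}
In the situation of Lemma \ref{growth}, the isomorphism relation $E$ on $Y^\circ$ is hyperfinite.
\end{lemma}

\begin{proof}
The metric $\rho$ is Borel by \eqref{borel}. Since $\beta(r)=O(r^D)$, there are arbitrarily large $r$ with $\beta(6r)\le6^{D+1}\beta(r)$. Choose such positive integers $r_1,r_2,\dots$ with $r_{i+1}\ge2r_i$.

By (b), there is a Borel set $Z_i\subseteq Y^\circ$ which is maximal among the sets whose distinct points are at distance greater than $2r_i$. Let $\pi_i(y)$ be the first point of $Z_i$ at distance at most $2r_i$ from $y$, and put $p_i=\pi_i\circ\dots\circ\pi_1$. These maps are Borel by (a), and
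\[
\rho(y,p_i(y))\le2(r_1+\dots+r_i)\le4r_i.
\]
The relations $p_i(y)=p_i(z)$ thus have finite classes, and they increase with $i$. Their union $F$ is a hyperfinite subrelation of $E$.

Suppose $y_1,\dots,y_t$ lie in one $E$-class and in distinct $F$-classes. For large $i$, the points $p_i(y_1),\dots,p_i(y_t)$ are distinct elements of $Z_i$ at distance at most $5r_i$ from $y_1$. The balls of radius $r_i$ around them are disjoint and lie in the ball of radius $6r_i$ around $y_1$. Hence $t\beta(r_i)\le\beta(6r_i)$, so $t\le6^{D+1}$. Now apply (c).
\end{proof}

Let $E_r$ be the equivalence relation on $Y^\circ$ generated by the pairs with $\rho(y,z)\le r$. The isomorphism relation is the increasing union of the $E_r$.

To describe $E_r$ we use Trofimov's extension \cite{Tr} of Gromov's theorem. It says that a connected, locally finite, vertex-transitive graph of polynomial growth has a partition into finite blocks, preserved by all automorphisms, such that the group induced on the set of blocks is finitely generated, virtually nilpotent, and has finite stabilizers.

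\begin{lemma}\label{lattice}
Let $c$ be a minimal presentation of a simple $\fr{g}$-module, with locus $Y$, and let $r\geq1$. There exist
\begin{itemize}
\item a point $z$ of an affine space, with locus $Z$, such that $\Bbbk(c)$ and $\Bbbk(z)$ have the same algebraic closure,
\item a group $\Gamma$ of birational transformations of $Z$ over $\Bbbk$, containing some $\bb{Z}^j$ with $j\le\dim\fr{g}\cdot(\dim Y+1)$ as a subgroup of finite index,
\end{itemize}
such that the finite correspondence $\{(\sigma c,\sigma z)\mid\sigma\in\Sigma\}$ induces a bijection $Y^\circ/E_r\to Z^\circ/\Gamma$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the $E_r$-class of $c$, and join two of its points if their distance is at most $r$. By Lemma \ref{growth} this is a connected, locally finite graph of polynomial growth. The stabilizer $G$ of $\Omega$ in $\Sigma$ consists of all $\sigma$ with $\sigma c\in\Omega$, and it acts transitively on $\Omega$. Take Trofimov's partition, and let $\Gamma=G/N$ be the group induced by $G$ on the blocks. It is finitely generated and virtually nilpotent, and it has finite stabilizers.

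Let $B_0$ be the block containing $c$. The Hausdorff distance defined by $\rho$ is a $\Gamma$-invariant metric on the blocks. So the distance from $B_0$ to $gB_0$ is at most $C|g|$, where $|g|$ is the word length and $C$ is a constant. Therefore the number of $g\in\Gamma$ with $|g|\le t$ is $O(\beta(Ct))=O(t^D)$.

Suppose that $\Gamma$ is not virtually abelian. Then it has a torsion-free nonabelian nilpotent subgroup of finite index. An element $g\neq1$ in the last nontrivial term of the lower central series of this subgroup has infinite order and satisfies $|g^i|=o(i)$. Any lift $\sigma\in G$ of $g$ then satisfies $\rho(c,\sigma^ic)=o(i)$. By Lemma \ref{distortion}, the orbit of $B_0$ under $g$ is finite. Since stabilizers are finite, $g$ has finite order, a contradiction. So $\Gamma$ contains some $\bb{Z}^j$ with finite index, and $j\le D$ by the growth estimate.

Choose blocks $B_1,\dots,B_t$ such that only the identity of $\Gamma$ fixes each of $B_0,\dots,B_t$. Let $z$ be the tuple of all coefficients of the polynomials
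\[
\prod_{y\in B_i}\Big(u_0+\sum_ly_lu_l\Big)\qquad(0\le i\le t),
\]
where the $y_l$ are the coordinates of $y$ and the $u_l$ are indeterminates. An element of $\Sigma$ fixes $z$ if and only if it preserves each $B_i$, that is, if and only if it lies in $N$. So $\Bbbk(z)$ is the fixed field of $N$. As $N$ is normal in $G$, the group $\Gamma$ acts faithfully on $\Bbbk(z)$. Thus for $g\in G$ we have $gz=f_g(z)$, where $f_g$ is a birational transformation of $Z$ over $\Bbbk$. Such transformations are defined everywhere on $Z^\circ$.

The stabilizer of $z$ preserves the finite set $B_0$, and the stabilizer of $c$ preserves every ball around $c$. Hence each of $c$ and $z$ is algebraic over the field generated by the other. Finally, for $\sigma,\sigma'\in\Sigma$,
\[
(\sigma c)\,E_r\,(\sigma'c)\iff\sigma'\in\sigma G\iff\sigma'z=f_g(\sigma z)\text{ for some }g\in G.\qedhere
\]
\end{proof}

Now let $\fr{g}$ be semisimple, with a Chevalley basis and flag variety $\ca{B}$. Call $\lambda\in\fr{h}^*$ dominant if no positive coroot takes a negative integer value on it. Let $\ca{D}_\lambda$ be the sheaf of twisted differential operators on $\ca{B}$ with infinitesimal character $\lambda$. For dominant $\lambda$, taking global sections gives a bijection from the isomorphism classes of simple $\ca{D}_\lambda$-modules with nonzero global sections to those of simple $\fr{g}$-modules with this infinitesimal character \cite{BB}.

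A simple $\fr{g}$-module is \emph{holonomic} if it arises in this way from a holonomic $\ca{D}_\lambda$-module. Every simple $\ca{D}_\lambda$-module on a curve is holonomic, so all simple $\fr{sl}_2$-modules are holonomic.

The Weyl group translates of the big cell cover $\ca{B}$. On each of these affine spaces $\ca{D}_\lambda$ has a standard trivialization, compatible with $\Sigma$. A simple holonomic module whose support meets the chart is the minimal extension of a connection on a dense open subset of an irreducible closed subvariety $W$ of the chart. It determines, and is determined by, $W$ and the isomorphism class of an irreducible integrable connection over the field $\bbc(W)$, see \cite[Section 3.4]{HTT}.

We therefore obtain a system of \emph{geometric descriptions} of the holonomic simple modules. Such a description consists of:
\begin{itemize}
\item a chart, a dominant $\lambda$, and the reduced Gr\"obner basis of the ideal of $W$ for a fixed monomial order;
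\item a subset $x_1,\dots,x_p$ of the coordinates which is a transcendence basis of $\bbc(W)$;
\item square matrices $C_1,\dots,C_p$ of polynomials on the chart and a polynomial $h(x_1,\dots,x_p)\ne0$, such that the connection is given by the operators $\partial_i-C_i/h$.
\end{itemize}
The discrete data, including sizes and degree bounds, select an affine space. The coordinates of the description are $\lambda$ and the coefficients of the polynomials.

\begin{lemma}\label{holonomic}
Let $c$ be a minimal geometric description with locus $Y$. The set $\Xi$ of geometric descriptions of $M_c$ lying in $Y$ is countable and has an isolated point in the classical topology.
\end{lemma}

\begin{proof}
The module $M_c$ determines $\lambda$ up to finitely many choices. Together with $\lambda$ and the chart it determines $W$. So $(\lambda,W)$ takes finitely many values on $\Xi$.

Fix $z_0\in\Xi$. Let $Y'$ be the set of $z\in Y$ which have the same $\lambda$ and the same Gr\"obner basis as $z_0$, and for which $h\ne0$. A point $z\in Y'$ lies in $\Xi$ if and only if some nonzero square matrix $u$ over $\bbc(W)$ intertwines the operators of $z_0$ with those of $z$. Indeed, the kernel of $u$ is a subconnection of an irreducible connection, so $u$ is invertible.

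In a basis of $\bbc(W)$ over $\bbc(x_1,\dots,x_p)$, the condition on $u$ is a system of the form considered in Lemma \ref{ode}. The set of $z\in Y'$ for which it has a nonzero solution of degree at most $t$ is constructible. By Lemma \ref{minimal} this set is finite. Hence $\Xi$ is countable.

Let $Z$ be an irreducible component of the Zariski closure of $\Xi$ over $\bbc$. The weight $\lambda$ and the Gr\"obner basis are constant on $Z$. Take $z_0\in\Xi\cap Z$ and apply Lemma \ref{ode} to the above system on $Z$. Shrink $Z_0$ so that it misses the other components. Since $\Xi\cap Z$ is Zariski dense in $Z$, there is a point $z_1\in\Xi\cap Z_0$. Near $z_1$ the degrees of the solutions are bounded, so a neighbourhood of $z_1$ contains only finitely many points of $\Xi$. Thus $z_1$ is isolated.
\end{proof}

\begin{lemma}\label{realization}
Let $\fr{g}$ be semisimple of rank at least $2$. For some $\ell\ge2$ there is a homomorphism $\ug\to\ca{W}_\ell[f^{-1}]$ whose image contains $\ca{S}$.
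\end{lemma}

\begin{proof}
It suffices that the image contain all $x_i$ and all $(x_1x_2)^2\partial_i$. Passing to a quotient, we may assume that $\fr{g}$ is simple of rank at least $2$, or that $\fr{g}=\fr{sl}_2\oplus\fr{sl}_2$.

The algebra $\fr{sl}_{\ell+1}$ acts by vector fields on $\bbc^\ell\subset\bb{P}^\ell$. The Fourier transform of this action is a homomorphism to $\ca{W}_\ell$ whose image contains all $x_i$ and all $x_i\partial_j$. This settles $\fr{sl}_{\ell+1}$ for $\ell\ge2$. The tensor square of the case $\ell=1$ settles $\fr{sl}_2\oplus\fr{sl}_2$.

Let $\fr{g}$ be simple and not of type $A$. Let $e$ be a highest root vector and $h$ the corresponding coroot. The positive eigenspaces of $\operatorname{ad}h$ form a Heisenberg algebra, with basis $e,p_j,q_j$ $(2\le j\le\ell)$ and $[p_j,q_j]=e$. Here $\ell\ge2$. Let $\fr{r}$ be the sum of this algebra and $\bbc h$. Joseph \cite[Section 4]{Jo} constructed a homomorphism $\ug\to\ca{U}(\fr{r})[e^{-1}]$ which is the identity on $\fr{r}$. We compose it with the homomorphism
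\[
e\mapsto x_1,\qquad q_j\mapsto x_j,\qquad p_j\mapsto x_1\partial_j,\qquad h\mapsto2x_1\partial_1+\sum_{j\ge2}x_j\partial_j.
\]
Since $eh-\sum_jq_jp_j$ maps to $2x_1^2\partial_1$, the image contains the required elements.
\end{proof}

The main theorem follows by combining these lemmas.

\begin{thm}\label{mainthm}
Let $A$ be a finitely generated complex algebra of finite Gelfand--Kirillov dimension, and let $\ca{P}_0$ be the set of presentations $c$ with $\dim\End M_c<\infty$.
\begin{itemize}
\item[(i).] There are Borel maps $\nu_1,\nu_2,\ldots:\ca{P}_0\to\ca{P}_0$ and $\iota:\ca{P}_0\to\bb{R}$ such that $M_{\nu_i(c)}\cong M_c$ and
\[
M_c\cong M_{c'}\iff\nu_i(c)=\nu_i(c')\text{ for all large }i\iff\iota(c)-\iota(c')\in\bb{Q}.
\]
\item[(ii).] If $A=\ug$ with $\fr{g}$ semisimple, isomorphism of holonomic simple modules is smooth.
\item[(iii).] If $A=\ug$ with $\fr{g}$ semisimple of rank at least $2$, isomorphism of simple modules is not smooth, and it is bireducible with $E_v$.
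\item[(iv).] If $A=\ug$ with $\fr{g}$ any finite dimensional Lie algebra, the set of isomorphism classes of simple modules is a countable disjoint union of sets $Y^\circ/\bigcup_rE_r$. Each $Y^\circ/E_r$ is identified by a finite correspondence with an orbit space $Z_r^\circ/\Gamma_r$. Here $\Gamma_r$ is a finitely generated virtually abelian group of birational transformations, of rank at most $\dim\fr{g}\cdot(\dim Y+1)$.
\end{itemize}
\end{thm}

\begin{proof}
The isomorphism classes presented by $\ca{P}_0$ form countably many $\Sigma$-orbits. For each orbit choose a minimal presentation of one of its members. Let $\ca{Y}$ be the disjoint union of the corresponding sets $Y^\circ$. For $c\in\ca{P}_0$ the set
\[
\Xi(c)=\{y\in\ca{Y}\mid M_y\cong M_c\}
\]
is nonempty and lies in a single $Y^\circ$. Together with Lemma \ref{lattice}, this proves (iv).

By Lemma \ref{minimal} the set $\Xi(c)$ is countable, and by \eqref{borel} the relation $y\in\Xi(c)$ is Borel. So (a) provides a Borel map $\nu_0$ with $\nu_0(c)\in\Xi(c)$. By Lemma \ref{hyperfinite}, isomorphism on $\ca{Y}$ is the union of increasing Borel equivalence relations $F_1\subseteq F_2\subseteq\cdots$ with finite classes. Let $\nu_i(c)$ be the first point of the $F_i$-class of $\nu_0(c)$. Let $\iota$ be the composition of $\nu_0$ with the reduction to $E_v$ given by (d). This proves (i).

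For (ii), form $\ca{Y}$ in the same way from minimal geometric descriptions, and define $\Xi(c)$ for each presentation $c$ of a holonomic simple module. Fix a countable base $U_1,U_2,\dots$ of the classical topology of the ambient union of affine spaces. By Lemma \ref{holonomic}, the set $\Xi(c)$ is countable, and some $U_j$ meets it in exactly one point. Assign to $c$ this point, for the least such $j$. The resulting map is Borel by \eqref{borel} and (a). Its value depends only on the isomorphism class of $M_c$, and it describes $M_c$. Composing with a Borel injection into $\bb{R}$ proves (ii).

For (iii), regard the $L_a$ as $\fr{g}$-modules by Lemma \ref{realization}. By Lemma \ref{family} they are simple, and $L_a\cong L_{a'}$ exactly when $a-a'\in\bb{Z}+\sqrt2\,\bb{Z}$. Enlarge $\Bbbk$ so that the homomorphism of Lemma \ref{realization} is defined over it, and fix $a_0\notin\Bbbk$. The annihilator in $\ug$ of $v\in L_{a_0}$ is defined over $\Bbbk(a_0)$ and is finitely generated. So $L_{a_0}$ has a presentation $c(a_0)$ whose coefficients are rational functions of $a_0$ over $\Bbbk$. Applying $\Sigma$, we see that $c(a)$ presents $L_a$ for every $a\notin\Bbbk$.

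A complete real valued Borel invariant would therefore give a Borel function on $\bb{R}\setminus\Bbbk$ whose nonempty fibres are cosets of $\bb{Z}+\sqrt2\,\bb{Z}$. But a measurable function invariant under a dense group of translations is constant almost everywhere, so its fibres cannot all be countable. Hence isomorphism of simple modules is not smooth. Bireducibility with $E_v$ follows from (i) and (d).
\end{proof}

\begin{rmk}
Smoothness already fails for simple generalized Verma modules over $\fr{sl}_{n+2}$, $n\ge2$, with the parabolic subalgebra $\fr{p}$ of \cite{CLNZ}. The $\fr{sl}_{n+1}$-modules $L_a$ have trivial central character. Extend them to $\fr{p}$, letting the central element $h_{n+2}$ of the Levi subalgebra act by a fixed $\mu\notin\bb{Q}$.

By Kostant's theorem \cite{Kos2}, the Casimir element of $\fr{sl}_{n+1}$ has rational eigenvalues on the tensor product of $L_a$ with any finite dimensional module. Comparing eigenvalues of the Casimir element of $\fr{sl}_{n+2}$ then shows that the vectors of $M_{\fr{p}}(L_a)$ killed by the nilradical are exactly those of $1\otimes L_a$. So the modules $M_{\fr{p}}(L_a)$ are simple, and their isomorphism classes are again parametrized by $\bbc/(\bb{Z}+\sqrt2\,\bb{Z})$.
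\end{rmk}

\begin{rmk}
Since $\ca{S}\subset\ca{W}_\ell\subset\ca{W}$, part (iii) also holds for the Weyl algebras $\ca{W}_\ell$ with $\ell\ge2$.

The growth hypothesis in (i) cannot be dropped. For the group $\bb{Z}^2\rtimes SL_2(\bb{Z})$, the modules induced from unitary characters of $\bb{Z}^2$ with trivial stabilizer are simple and finitely presented. Their isomorphism relation comes from a free action of a non-amenable group preserving a probability measure. It is therefore not reducible to $E_v$, see \cite{DJK,JKL}.
\end{rmk}

\begin{rmk}
We do not know whether the chain $E_1\subseteq E_2\subseteq\cdots$ in (iv) always stabilizes. If it does, each of the countably many families of simple modules is a single orbit space $Z^\circ/\Gamma$.
\end{rmk}

\end{document}
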